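\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^{1}}
\newcommand{\Aff}{\mathbb{A}^{1}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title{Galois Covers and Radical Towers over a Very General Riemann Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the least degree of a Galois cover of the Riemann sphere which maps onto a very general Riemann surface of genus $g$. It is $\lfloor (g+3)/2\rfloor!$ for every $g\ge 1$. We also show that a parametrization of such a surface by radicals of prime power order, with arbitrary auxiliary irrationalities, needs at least $g/2$ radicals. It follows that a solvable cover of the sphere which maps onto the surface has degree at least exponential in $g$. These results come from a reduction from genus $g$ to genus $g-2$, obtained by sewing a torus to a lower genus surface along two tubes.
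\end{abstract}

\section{Introduction}

In this paper we ask how far the Galois group of an algebraic function can be reduced by means of auxiliary irrationalities. Let $X$ be a very general compact Riemann surface of genus $g$, and let $Y\to\PP$ be a Galois cover with group $G$ such that $Y$ maps onto $X$. We prove that
\begin{equation}
|G|\ge k_g!,\qquad k_g=\left\lceil \frac g2\right\rceil+1,
\label{main}
\end{equation}
and that this bound is attained in every genus. We also prove that at least $\lceil g/2\rceil$ successive radicals of prime power order must be adjoined to $\C(z)$ before the resulting field can contain $\C(X)$.

The subject goes back to a question of Enriques on the solution of equations $P(x,y)=0$ by radicals in a parameter. Zariski \cite{Z} proved that for $g\ge 7$ no map $X\to\PP$ has solvable monodromy. He conjectured that the same holds for every $Y$ which maps onto $X$. Maps defined on $X$ itself are now well understood: for $g\ge4$ the indecomposable ones have symmetric or alternating monodromy \cite{GM},\cite{GS}. These results rest on counting branch points, which gives no restriction when the genus of $Y$ is unbounded. Passing to $Y$ does make a difference for special surfaces, as the examples of \cite{PS},\cite{PRS} show. For arbitrary $Y$ the only general bound that we know of in the literature is the gonality bound, by which $Y\to\PP$ has degree at least $k_g$. We replace it by the exact value \eqref{main} for Galois covers and by an exponential bound for solvable covers. We do not prove Zariski's conjecture itself, which says that for $g\ge 7$ no number of radicals is enough.

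\medskip
Section \ref{Sect_Corr} collects the facts that we need about very general curves. It also attaches a correspondence on $X$, and hence a divisor class, to each element of $G$.

\medskip
In Section \ref{Sect_Sew} we realize $X$ by sewing a torus to a surface $X_1$ of genus $g-2$ along two tubes of incommensurable lengths. The canonical class then specializes to a point of infinite order on a circle. By the strong Franchetta theorem, the Galois conjugates of any divisor class add up to a multiple of the canonical class. Comparing these two facts forces $Y$ to break. The outcome is Theorem \ref{Theorem_Red}, which gives a Galois cover mapping onto $X_1$ whose group is a controlled subgroup of $G$. Decomposition groups on degenerate curves were used by P\'al \cite{Pa} in the related problem of solvable points.

\medskip
Section \ref{Sect_Tower} applies the reduction to towers of covers. Theorem \ref{Theorem_Tower} contains the bound on the number of radicals. It also gives the sharp inequality $\sum(d_i-1)\ge\lceil g/2\rceil$ for a tower of arbitrary covers of degrees $d_i$. In Corollary \ref{Cor_Solv} we deduce that a solvable cover mapping onto $X$ has degree at least $2^{2g/13}$.

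\medskip
In Section \ref{Sect_Order} we show that the subgroup can be chosen with index at least $k_g$, and we obtain \eqref{main} in Theorem \ref{Theorem_Order}. We finish with the examples of genus at most seven.

\section{Correspondences on a Very General Riemann Surface}
\label{Sect_Corr}

Unless described as stable, a curve is smooth, projective and connected over an algebraically closed field of characteristic zero. We write $K_X$ for the canonical class of $X$ and $J(X)$ for its Jacobian. A complex curve of genus $g\ge1$ is \emph{very general} if its moduli point lies in no proper subvariety of $M_g$ defined over $\overline{\Q}$.

Every curve of genus $g$ has a map to $\PP$ of degree at most $k_g$ \cite{ACGH}. If $X$ is very general then \cite{Ko}
\begin{equation}
\mathrm{End}\,J(X)=\Z,
\label{End}
\end{equation}
so that $J(X)$ is simple.

From now on in this section $X$ is very general of genus $g\ge3$. We need the pointed Brill--Noether inequality of \cite[Theorem 4.5]{EH}. Let $x\in X$ be a general point and let $B$ be any line bundle with $0\le \deg B\le 2g-2$. If the sections of $B$ vanish at $x$ to the orders $a_0<\dots<a_{i-1}$, where $i=h^0(B)$, then
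\begin{equation}
h^0(B)\,h^1(B)+\sum_{l=0}^{i-1}(a_l-l)\le g.
\label{BN}
\end{equation}

Let $F=\C(M_g)$ and let $X_F$ be the generic curve of genus $g$. Both $X$ and $X_{\overline F}$ are obtained by base change from the generic curve over $\overline{\Q}(M_g)$. The fields $\C$ and $\overline F$ are algebraically closed and have the same transcendence degree over $\overline{\Q}(M_g)$. Hence some field isomorphism $\C\simeq\overline F$ carries $X$ to $X_{\overline F}$. We use the strong Franchetta theorem \cite{Me},\cite{Kou},\cite{Sc} in the following form.

\begin{theorem}
\label{Theorem_Fr}
For $g\ge 3$, every class in $\Pic(X_{\overline F})$ which is fixed by $\mathrm{Gal}(\overline F/F)$ is an integer multiple of the canonical class.
\end{theorem}

By a \emph{uniformization} $(Y,G,f)$ of a curve $X$ we mean a curve $Y$, a finite group $G\subset\mathrm{Aut}\,Y$ with $Y/G\simeq\PP$, and a non-constant map $f:Y\to X$. We put
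\[
a=\deg f,\qquad H=\{\sigma\in G:\ f\sigma=f\}.
\]
For a subgroup $A\subset G$ we write $e_A=|A|^{-1}\sum_{\sigma\in A}\sigma\in\Q[G]$.

Each $\sigma\in G$ defines a correspondence $(f\sigma)_*f^*$ on $X$. By \eqref{End} it acts on $J(X)$ as an integer $t(\sigma)$, with $t(1)=a$. Up to sign this is the classical valence, which is used to bound degrees of correspondences in \cite{LM}. The class
\begin{equation}
c(\sigma)=\big[(f\sigma)_*f^*(x)-t(\sigma)\,x\big]\in\Pic(X)
\label{cdef}
\end{equation}
is therefore independent of $x\in X$, and it has degree $a-t(\sigma)$. Since the right hand side is a constant morphism of $x$, formula \eqref{cdef} remains valid for points over any algebraically closed extension field. We extend $t$ linearly to $\Q[G]$ and $c$ linearly to $\Z[G]$.

\begin{lemma}
\label{Lemma_t}
If $\sigma\notin H$ then $t(\sigma)<a$.
\end{lemma}

\noindent{\bf Proof.}
Let $\omega\neq0$ be a holomorphic 1-form on $X$. Then $f_*(f\sigma)^*\omega=t(\sigma)\omega$. Hence the $L^2$ product of $(f\sigma)^*\omega$ and $f^*\omega$ equals $t(\sigma)\|\omega\|^2$. Both forms have squared norm $a\|\omega\|^2$. Thus $t(\sigma)\le a$, and equality implies that $(f\sigma)^*\omega=f^*\omega$ for all $\omega$. In that case $f\sigma=f$, because the canonical map of $X$ is an embedding. \hfill$\square$

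\section{Galois Covers over a Sewn Riemann Surface}
\label{Sect_Sew}

\subsection{The Two-Tube Sewing Scheme}

Let $g\ge3$. Let $X_1$ be any complex curve of genus $g-2$ and let $X_2$ be a torus. Identify two points of $X_1$ with two points of $X_2$ to form a stable curve $X_0$ of genus $g$ with two nodes. Its universal deformation \cite{DM} is a stable curve $\mathcal X$ over
\[
R=\C[[\epsilon_1,\ldots,\epsilon_{3g-3}]].
\]
We choose the parameters so that $\mathcal X$ is given formally at the two nodes by the sewing relations
\begin{equation}
z_1z_1'=\epsilon_1,\qquad z_2z_2'=\epsilon_2,
\label{sew}
\end{equation}
where $z_i$ restricts to a local coordinate on $X_1$. The generic fibre of $\mathcal X$ is the base change of $X_F$ under an embedding of $F$ in the fraction field of $R$.

Give $R$ the monomial valuation $v$ with $v(\epsilon_i)=\ell_i$, where the $\ell_i$ are positive real numbers which are linearly independent over $\Q$. Extend $v$ to an algebraic closure of the fraction field and let $L$ be the completion. Then $L$ is algebraically closed, with divisible value group and residue field $\C$.

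The skeleton of $X_L$ is the circle
\[
\Gamma=\R/\ell\Z,\qquad \ell=\ell_1+\ell_2,
\]
on which we place $X_1$ at $0$ and $X_2$ at $\ell_1$. Let $L'$ be a complete algebraically closed real-valued extension of $L$. The retraction $\rho:X(L')\to\Gamma$ is given by
\begin{equation}
\rho(x)=\left\{
\begin{array}{ll}
0, & \mbox{if $x$ reduces to a smooth point of $X_0$ on $X_1$},\\
\ell_1, & \mbox{if $x$ reduces to a smooth point of $X_0$ on $X_2$},\\
v(z_1(x)), & \mbox{if $x$ reduces to the first node},\\
-v(z_2(x)), & \mbox{if $x$ reduces to the second node}.
\end{array}\right.
\label{rho}
\end{equation}
It factors through the Berkovich space of $X_L$ \cite{BPR}. In particular, if $x$ is given by an embedding $L(X)\to L'$, then $\rho(x)$ depends only on the valuation which $x$ induces on $L(X)$.

The next lemma is a case of the specialization of divisors from curves to graphs \cite{Ba}.

\begin{lemma}
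\label{Lemma_rho}
The additive extension of $\rho$ is a homomorphism $\Pic(X_{L'})\to\R/\ell\Z$, and $\rho(K_X)=2\ell_1$.
\end{lemma}

\noindent{\bf Proof.}
By the slope formula \cite[Theorem 5.15]{BPR}, a principal divisor retracts to the divisor of a continuous piecewise linear function on $\Gamma$ with integer slopes. Let this function have slope $m_j$ on $[\gamma_{j-1},\gamma_j]$, where $\gamma_0<\dots<\gamma_n=\gamma_0+\ell$, and put $m_{n+1}=m_1$. Then
\[
\sum_{j=1}^n(m_{j+1}-m_j)\gamma_j=m_1\ell-\sum_{j=1}^n m_j(\gamma_j-\gamma_{j-1})=m_1\ell .
\]
Thus $\rho$ vanishes on principal divisors.

Choose a section of the dualizing sheaf of $X_0$ with non-zero residues at both nodes, and lift it to a section of the relative dualizing sheaf of $\mathcal X$. The zero scheme of the lift is finite and flat over $R$ and avoids the nodes. It has degree $2g-4$ on $X_1$ and degree $2$ on $X_2$. Hence $\rho(K_X)=2\ell_1$. \hfill$\square$

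\medskip
Let $\bar\rho$ be the composition of $\rho$ with the projection to the $\Q$-vector space $\R/\ell\Q$. Since $\ell_1/\ell$ is irrational, we have
\begin{equation}
\bar\rho(K_X)\neq0.
\label{nontorsion}
\end{equation}

\subsection{Reduction to Genus $g-2$}

We now pass from a uniformization of $X$ to one of $X_1$. The element $\theta$ below is chosen according to the application.

\begin{theorem}
\label{Theorem_Red}
Let $(Y,G,f)$ be a uniformization of a very general curve $X$ of genus $g\ge3$, and let $X_1$ be any complex curve of genus $g-2$. Suppose that $\theta=\sum n_\sigma\sigma\in\Q[G]$ satisfies
\[
\sum_{\sigma\in G} n_\sigma=0,\qquad t(\theta)\neq0.
\]
Then there are a subgroup $D\subset G$ and a uniformization $(Y_1,D,f_1)$ of $X_1$ such that $f_1$ is invariant under $D\cap H$ and
\begin{equation}
e_H\,\theta\,e_D\neq0.
\label{eHeD}
\end{equation}
\end{theorem}

\noindent{\bf Proof.}
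We may assume that the $n_\sigma$ are integers. Transport the uniformization to $\overline F$ as in Section \ref{Sect_Corr}, and extend the embedding $F\to L$ to $\overline F$.

The class $c(\theta)$ has degree $-t(\theta)\ne0$, and it has finitely many conjugates under $\mathrm{Gal}(\overline F/F)$. By Theorem \ref{Theorem_Fr} their sum is $nK_X$, and $n\neq0$ by comparison of degrees. It follows from \eqref{nontorsion} that $\bar\rho$ is non-zero on one of the conjugates. Replace the uniformization by the corresponding conjugate. This leaves the curve $X_{\overline F}$, the abstract groups $H\subset G$ and the integers $t(\sigma)$ unchanged. After base change to $L$ we have a uniformization of $X_L$ for which
\begin{equation}
\bar\rho(c(\theta))\neq0.
\label{cnonzero}
\end{equation}

Let $v_1$ be the valuation of $L(X)$ attached to the component $X_1$. It extends $v$, has the same value group and has residue field $\C(X_1)$. Let $L'$ be a completed algebraic closure of $(L(X),v_1)$ and let $x\in X(L')$ be the tautological point. This point reduces to the generic point of $X_1$, so that $\rho(x)=0$. From \eqref{cdef} and Lemma \ref{Lemma_rho} we obtain
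\[
\bar\rho(c(\theta))=\sum_{y\in f^{-1}(x)}\ \sum_{\sigma\in G}n_\sigma\,\bar\rho(f(\sigma y)).
\]
By \eqref{cnonzero} the inner sum is non-zero for some $y\in Y(L')$. Fix this $y$ and define a linear map
\[
u:\Q[G]\to\R/\ell\Q,\qquad u(\sigma)=\bar\rho(f(\sigma y)),
\]
so that $u(\theta)\neq0$.

The point $y$ is an embedding $L(Y)\to L'$. It induces a valuation $w$ of $L(Y)$ which extends $v_1$. Let $D\subset G$ be the decomposition group of $w$. For $\tau\in D$ the points $\tau y$ and $y$ induce the same valuation on $L(Y)$. Hence $f(\sigma\tau y)$ and $f(\sigma y)$ induce the same valuation on $L(X)$, and $u(\sigma\tau)=u(\sigma)$. We also have $u(\eta\sigma)=u(\sigma)$ for $\eta\in H$. Therefore
\[
u(e_H\theta e_D)=u(\theta)\neq0,
\]
which proves \eqref{eHeD}.

It remains to construct $Y_1$. The residue field of $w$ is a finite extension of $\C(X_1)$. It is thus the function field of a complex curve $Y_1$ with a non-constant map $f_1:Y_1\to X_1$. Write $L(Y)^G=L(z)$ and let $w_0$ be the restriction of $w$ to $L(z)$. The value group of $L$ is divisible and has finite index in that of $w$, so the value groups of $v$, $w_0$ and $w$ coincide. Since the residue characteristic is zero, the inertia group of $w$ is trivial. Thus $D$ acts faithfully on $\C(Y_1)$, and its fixed field is the residue field of $w_0$ (e.g. \cite[Chapter 5]{EP}).

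This fixed field is rational. Indeed, some element of $L(z)$ has a residue which is transcendental over $\C$. Write it as a constant times a quotient of products of linear polynomials, each scaled to have value zero. One of these linear polynomials, say $z'$, has transcendental residue. Then $w_0$ is the Gauss valuation in $z'$, and its residue field is generated over $\C$ by the residue of $z'$. Hence $Y_1/D\simeq\PP$.

Finally, $D\cap H$ fixes $L(X)$ pointwise. It therefore fixes $\C(X_1)$ pointwise, so that $f_1$ is invariant. \hfill$\square$

\section{Towers of Covers}
\label{Sect_Tower}

\subsection{The Weight of a Tower}

A \emph{tower for $X$} is a sequence of covers of curves
\begin{equation}
Z_r\to Z_{r-1}\to\dots\to Z_0=\PP
\label{tower}
\end{equation}
together with a non-constant map $Z_r\to X$. Let $\Omega(d)$ be the number of prime factors of $d$, counted with multiplicity. A cover of degree $d$ is given the \emph{weight}
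\[
\left\{
\begin{array}{ll}
1, & \mbox{if it is cyclic and $d>1$ is a prime power},\\
\Omega(d), & \mbox{if it is any other Galois cover},\\
d-1, & \mbox{if it is not Galois}.
\end{array}\right.
\]
The weight is always at most $d-1$, and it is at most $\Omega(d)$ for every Galois cover. The weight of a tower is the sum of the weights of its steps.

\begin{theorem}
\label{Theorem_Tower}
Let $X$ be very general of genus $g\ge1$. Then the least weight of a tower for $X$ is $\lceil g/2\rceil$. In particular:

(i) If $\C(X)$ embeds over $\C$ in a field obtained from $\C(z)$ by adjoining $r$ successive radicals of prime power order, then $r\ge\lceil g/2\rceil$.

(ii) If the steps of a tower for $X$ have degrees $d_1,\ldots,d_r$, then $\sum_i(d_i-1)\ge\lceil g/2\rceil$.
\end{theorem}

\noindent{\bf Proof.}
A map $X\to\PP$ of degree at most $k_g$ is a tower of weight at most $\lceil g/2\rceil$. We prove the lower bound by induction on $g$. For $g=1,2$ it holds because $\PP$ does not map onto $X$.

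Let $g\ge3$. Among the towers of least weight choose one for which $Z_r\to\PP$ has least degree, and omit any steps of degree one. Then $Z_r\to X$ does not factor through $Z_{r-1}$. If the last step is cyclic of order $p^e$, then $Z_r\to X$ does not factor through the quotient of $Z_r$ by the subgroup of order $p$ either.

Let $Y$ be the Galois closure of $Z_r\to\PP$, with group $G$, and write $Z_i=Y/G_i$. Let $f:Y\to X$ be the composite map, so that $G_r\subset H$. By the previous paragraph we can choose $\sigma\in G_{r-1}\setminus H$. In the cyclic case of order $p^e$ we can choose it to have order $p$ in $G_{r-1}/G_r$.

By Lemma \ref{Lemma_t}, Theorem \ref{Theorem_Red} applies to $\theta=\sigma-1$. We take $X_1$ to be very general of genus $g-2$. If $\sigma$ belonged to $HD$ we would have $e_H\sigma e_D=e_He_D$, contrary to \eqref{eHeD}. Hence
\begin{equation}
\sigma\notin G_rD.
\label{notin}
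\end{equation}

Put $D_i=D\cap G_i$. Since $f_1$ is invariant under $D_r$, the curves $Y_1/D_i$ form a tower for $X_1$. Its $i$th step has degree
\[
[D_{i-1}:D_i]\le[G_{i-1}:G_i].
\]
If the original step is Galois then so is the new one, and its group is a subgroup of $G_{i-1}/G_i$. Thus no step increases in weight.

By \eqref{notin}, $D_{r-1}$ does not act transitively on $G_r\backslash G_{r-1}$, so that the degree of the last step strictly decreases. If that step was cyclic of order $p^e$, then the image of $D_{r-1}$ in $G_{r-1}/G_r$ does not contain the unique subgroup of order $p$. It is therefore trivial, and the weight drops from one to zero. In the other two cases the weight drops because $\Omega(d)$, respectively $d-1$, does.

The original tower thus has weight at least $\lceil (g-2)/2\rceil+1=\lceil g/2\rceil$. Statement (ii) is immediate. Statement (i) follows because a radical of prime power order generates a cyclic extension of prime power degree. \hfill$\square$

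\begin{remark}
An $n$th root is equivalent to one radical of prime power order for each distinct prime dividing $n$. Theorem \ref{Theorem_Tower} therefore applies to arbitrary radicals when they are counted in this way.
\end{remark}

\subsection{Solvable Covers}

We next bound the degree of a single cover in terms of its monodromy group. We use two results on a primitive permutation group $P$ of degree $d$. If $P$ is solvable then \cite{Pf},\cite{W}
\begin{equation}
|P|\le d^{13/4}.
\label{PW}
\end{equation}
In general one of the following holds \cite[Theorem 1.1]{Mar}: either $|P|<d^{1+\log_2d}$; or $P$ is one of $M_{11},M_{12},M_{23},M_{24}$ in its 4-transitive action; or
\begin{equation}
(A_b)^c\subset P\subset S_b\wr S_c,\qquad d=\binom{b}{h}^{c},
\label{Cameron}
\end{equation}
for some $c\ge1$ and $1\le h<b$.

\begin{corollary}
\label{Cor_Solv}
Let $Z\to\PP$ be a cover of degree $n$ such that $Z$ maps onto a very general curve of genus $g\ge1$.

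(i) If the monodromy group is solvable then $n\ge2^{2g/13}$.

(ii) If $m\ge4$ and no alternating group of degree greater than $m$ is a subquotient of the monodromy group, then
\[
g\le2\,(m+\log_2n)\log_2n.
\]
\end{corollary}

\noindent{\bf Proof.}
Factor the cover as a tower \eqref{tower} of indecomposable steps of degrees $d_i$. Their monodromy groups $P_i$ are primitive, and they are subquotients of the monodromy group of $Z\to\PP$. In a fixed algebraic closure, let $E_i$ be the Galois closure of $\C(Z_i)$ over $\C(Z_{i-1})$. The compositum $E_1\cdots E_i$ contains $\C(Z_i)$. It is Galois over $E_1\cdots E_{i-1}$ with group a subgroup of $P_i$. Theorem \ref{Theorem_Tower} applied to these fields gives
\[
\frac g2\le\sum_i\Omega(|P_i|)\le\sum_i\log_2|P_i|.
\]
Since $\prod d_i=n$, statement (i) follows from \eqref{PW}.

For (ii) it suffices to check that $\log_2|P_i|\le(m+\log_2d_i)\log_2d_i$. This is immediate in the first case above, and it holds for the four Mathieu groups by inspection of their orders. In the case \eqref{Cameron} it follows from $|P_i|\le b^{bc}c^c$, $b\le m$ and $b^c\le d_i$. \hfill$\square$

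\section{The Order of the Galois Group}
\label{Sect_Order}

\subsection{Curves in the Jacobian}

To bound the index of $D$ we need a gonality estimate for curves which map to $J(X)$. For very general abelian varieties such estimates are due to Pirola \cite{Pi}, Alzati and Pirola \cite{AP}, Voisin \cite{V} and Martin \cite{Ma}. We need a sharp version for Jacobians, and we give a full proof. As in those papers, the basic constraint is that traces of 2-forms vanish along a rational family. We express it through the rank two bundles of Collino and Pirola \cite{CP}.

\begin{proposition}
\label{Prop_Gon}
Let $X$ be very general of genus $g\ge3$. Let $Z$ be a curve with a non-zero homomorphism $\varphi:J(Z)\to J(X)$ and a map $\pi:Z\to\PP$ of degree $k$. Then $k\ge k_g$.
\end{proposition}

We first construct the bundles. Since $J(X)$ is simple, $\varphi$ is surjective, and $\varphi\varphi^{\vee}$ is multiplication by a positive integer $n$. The maps
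\[
\alpha=\varphi^*:H^0(K_X)\to H^0(K_Z),\qquad
\beta=n^{-1}(\varphi^\vee)^*:H^0(K_Z)\to H^0(K_X)
\]
satisfy $\beta\alpha=1$.

The triple $(X,Z,\varphi)$ is the fibre of a family over a smooth $\overline\Q$-variety, taken at a complex point over the generic point. This variety dominates $M_g$. By generic smoothness its Kodaira--Spencer map to $H^1(T_X)$ is surjective at our point. Composing a linear section with the Kodaira--Spencer map for $Z$ gives a linear map
\[
H^1(T_X)\to H^1(T_Z),\qquad q\mapsto\xi_q .
\]
Let $\ker q\subset H^0(K_X)$ and $\ker\xi_q\subset H^0(K_Z)$ denote the kernels of cup product with $q$ and $\xi_q$. Cup product is the derivative of the period map, and $\alpha,\beta$ come from morphisms of variations of Hodge structure. Hence
\begin{equation}
\alpha(\ker q)\subset\ker\xi_q,\qquad \beta(\ker\xi_q)\subset\ker q.
\label{kernels}
\end{equation}

A Schiffer variation at $x\in X$ is a non-zero element $q_x$ of $H^1(T_X)=H^0(2K_X)^*$ given by evaluation at $x$. For $0\le s\le g$ let $Q_s$ be the irreducible variety of $s$-tuples of Schiffer variations at distinct points $x_1,\ldots,x_s$ which impose independent conditions on $H^0(K_X)$. We denote such a tuple by its sum $q=\sum q_{x_i}$ and put $S=\sum x_i$. Since $q\cup\omega$ is the functional $\omega'\mapsto q(\omega\omega')$, we have
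\[
\ker q=H^0(K_X-S),
\]
of dimension $g-s$.

For $q\in Q_s$ let
\[
0\to\mathcal O_Z\to \mathcal E_q\to K_Z\to0
\]
be the extension with class $\xi_q$. A holomorphic 1-form lifts to $\mathcal E_q$ exactly when it lies in $\ker\xi_q$. Let $V_q\subset H^0(\mathcal E_q)$ be the preimage of $\alpha(\ker q)$. By \eqref{kernels} there is an exact sequence
\begin{equation}
0\to\C\cdot1\to V_q\to H^0(K_X-S)\to0.
\label{Vq}
\end{equation}
Let $\mathcal G_q\subset\pi_*\mathcal E_q$ be the subsheaf generated by $V_q$. It is a vector bundle on $\PP$. The pairs $(\mathcal E_q,V_q)$ form an algebraic family, so the rank of $\mathcal G_q$ takes its maximal value $N_s$ on a dense open subset of $Q_s$.

\begin{lemma}
\label{Lemma_rank}
We have $N_0\ge2$, $N_g=1$ and $N_s\le k$ for all $s$.
\end{lemma}

\noindent{\bf Proof.}
For $s=0$ the extension splits and $V_q$ contains a non-zero section of each summand. For $s=g$ we have $V_q=\C\cdot1$.

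The generic fibre of $\pi_*\mathcal E_q$ has dimension $2k$ over $\C(\PP)$. Since $\det \mathcal E_q=K_Z$, it carries the non-degenerate alternating form
\[
(e,e')\mapsto\mathrm{Tr}_\pi(e\wedge e'),
\]
with values in the rational 1-forms on $\PP$. For global sections $e,e'$ the value is a holomorphic 1-form on $\PP$ and so vanishes. Thus $V_q$ spans an isotropic subspace, which has dimension at most $k$. \hfill$\square$

\begin{lemma}
\label{Lemma_stop}
Let $0\le s<g$ and put $j=g-s+1-N_s$. If $N_{s+1}\le N_s$ and $j\ge2$, then $2(s+j)\le g$.
\end{lemma}

\noindent{\bf Proof.}
Take $q\in Q_s$ for which $\mathcal G_q$ has rank $N_s$. For $p\in\PP$ the kernel of the map from $V_q$ onto the fibre of $\mathcal G_q$ at $p$ has dimension $j$. It does not contain the section $1$, which vanishes nowhere. By \eqref{Vq} it maps isomorphically onto a subspace
\[
R_p\subset H^0(K_X-S),\qquad \dim R_p=j,
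\]
and the $R_p$ form a vector bundle on $\PP$.

Let $x\notin S$ be a point at which some element of $H^0(K_X-S)$ is non-zero. We claim that $x$ is a common zero of $R_p$ for some $p$.

Suppose not. Let $V'\subset V_q$ be the preimage of $H^0(K_X-S-x)$. This hyperplane contains none of the above kernels. It therefore maps onto every fibre of $\mathcal G_q$ and generates $\mathcal G_q$. Put $q_\lambda=q+\lambda q_x$, so that $q_\lambda\in Q_{s+1}$ for $\lambda\neq0$. The bundles $\mathcal E_{q_\lambda}$ are the fibres of the extension $\mathcal E$ on $Z\times\Aff$ with class $\xi_q+\lambda\xi_{q_x}$. By \eqref{kernels}, every form in $\alpha(H^0(K_X-S-x))$ is annihilated by both $\xi_q$ and $\xi_{q_x}$, and so lifts to a section of $\mathcal E$. Lifts of a basis, together with $1$, generate a subsheaf
\[
\mathcal H\subset(\pi\times1)_*\mathcal E
\]
on $\PP\times\Aff$. These sections span $V_{q_\lambda}$ for $\lambda\neq0$ and span $V'$ for $\lambda=0$. Hence $\mathcal H$ has rank at most $N_{s+1}\le N_s$, and there is a surjection
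\begin{equation}
\mathcal H/\lambda\mathcal H\to\mathcal G_q .
\label{onto}
\end{equation}
The sheaf $\mathcal H$ is torsion free, so $\mathcal H/\lambda\mathcal H$ has the same rank as $\mathcal H$. It follows that the kernel of \eqref{onto} has finite support, and \eqref{onto} is surjective on global sections. Moreover $H^1(\mathcal H)=0$, because $\mathcal H$ is a quotient of a trivial bundle on $\PP\times\Aff$. Thus $H^0(\mathcal H)\to H^0(\mathcal H/\lambda\mathcal H)$ is also surjective.

Consequently every element of $V_q$ extends to a section of $\mathcal E$. Let $\omega(\lambda)\in H^0(K_Z)[\lambda]$ be the image of such a section. Then $\omega(\lambda)\in\ker\xi_{q_\lambda}$, and \eqref{kernels} gives
\[
\beta\omega(\lambda)\in H^0(K_X-S-x)
\]
for $\lambda\ne0$. By continuity the same holds for $\lambda=0$. But $\beta\omega(0)$ is an arbitrary element of $H^0(K_X-S)$. This contradicts the choice of $x$ and proves the claim.

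Consider the closed set of pairs $(x,p)\in X\times\PP$ such that $x$ is a common zero of $R_p$. Its fibres over $\PP$ are finite, and by the claim it maps onto $X$. It thus contains an irreducible one-dimensional subvariety $\Delta$ which maps onto both factors. The fibres $\Delta_p\subset X$ are linearly equivalent divisors which are not all equal. For general $p$ the divisor $\Delta_p$ is reduced and disjoint from $S$, so that $R_p\subset H^0(K_X-S-\Delta_p)$. Hence the line bundle $B=K_X-\Delta_p$ satisfies
\begin{equation}
0\le\deg B\le 2g-2,\qquad h^1(B)\ge2,\qquad h^0(B-S)\ge j.
\label{B}
\end{equation}

The effective divisors $S$ of degree $s$ for which some $B$ satisfies \eqref{B} form a closed set, by semicontinuity and the properness of the Picard varieties. We have shown that this set is dense. It therefore contains $S=sx$ for a general point $x$. Take a corresponding $B$ and put $i=h^0(B)$. The last $j$ vanishing orders of $B$ at $x$ are at least $s$, so each of them contributes at least $\max(0,s+j-i)$ to the sum in \eqref{BN}. Since $j\ge2$ we find
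\[
g\ge 2i+j\max(0,s+j-i)\ge2(s+j).
\]
\hfill$\square$

\medskip
\noindent{\bf Proof of Proposition \ref{Prop_Gon}.}
By Lemma \ref{Lemma_rank} there is a least $s<g$ with $N_{s+1}\le N_s$, and for this $s$ we have $N_s\ge s+2$. Put $j=g-s+1-N_s$. If $j\le1$ then $N_s\ge g-s$, and adding the two inequalities gives $2N_s\ge g+2$. If $j\ge2$ then Lemma \ref{Lemma_stop} gives
\[
N_s=g+1-(s+j)\ge\frac g2+1.
\]
In both cases $k\ge N_s\ge k_g$. \hfill$\square$

\subsection{The Least Galois Degree}

Theorem \ref{Theorem_Red} and Proposition \ref{Prop_Gon} together give \eqref{main}.

\begin{theorem}
\label{Theorem_Order}
Let $X$ be very general of genus $g\ge1$. The least degree of a Galois cover $Y\to\PP$ such that $Y$ maps onto $X$ is
\[
k_g!=\left\lfloor\frac{g+3}{2}\right\rfloor!\,.
\]
\end{theorem}

\noindent{\bf Proof.}
The Galois closure of a map $X\to\PP$ of degree at most $k_g$ has degree at most $k_g!$. We show by induction on $g$ that $|G|\ge k_g!$ for every uniformization $(Y,G,f)$. For $g=1,2$ this says that $G$ is non-trivial, which is clear.

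Let $g\ge3$ and consider the right $\Q[G]$-module
\[
M=\Hom(J(Y),J(X))\otimes\Q .
\]
For any subgroup $A\subset G$ we have
\begin{equation}
Me_A\simeq\Hom(J(Y/A),J(X))\otimes\Q .
\label{MA}
\end{equation}
Let $\theta$ be the sum of the primitive central idempotents of $\Q[G]$ which do not annihilate $M$. Then $\theta$ acts as the identity on $M$, and $M$ is a faithful module over $\theta\,\Q[G]$. Since $Y/G\simeq\PP$ we have $Me_G=0$, so the coefficients of $\theta$ add up to zero. Since $f_*\in M$ we have $f_*\theta=f_*$, so that $t(\theta)=t(1)=a\neq0$.

Apply Theorem \ref{Theorem_Red} to $\theta$, with $X_1$ very general of genus $g-2$. By \eqref{eHeD} we have $\theta e_D\neq0$, and faithfulness gives $Me_D\neq0$. By \eqref{MA} there is a non-zero homomorphism $J(Y/D)\to J(X)$. Proposition \ref{Prop_Gon}, applied to the map $Y/D\to\PP$, shows that
\[
[G:D]\ge k_g.
\]
On the other hand $(Y_1,D,f_1)$ is a uniformization of $X_1$. By induction $|D|\ge k_{g-2}!=(k_g-1)!$. Hence $|G|\ge k_g!$. \hfill$\square$

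\subsection{Genus at Most Seven}

For $g=1,2$ the least Galois degree is $2$ and one square root suffices.

For $g=3,4$ the curve $X$ is a triple cover of $\PP$. Cardano's formula uses a square root and a cube root and has a Galois group of order $6$. By Theorems \ref{Theorem_Tower} and \ref{Theorem_Order}, auxiliary irrationalities can reduce neither the number of prime power radicals nor the order of the group.

For $g=5,6$ the curve $X$ is a fourfold cover of $\PP$ and the least Galois degree is $24$. The solution of the quartic uses four radicals of prime order, while Theorem \ref{Theorem_Tower} shows that three are necessary.

For $g=7$ the least Galois degree is $120$, and it is attained by the group $S_5$. A parametrization by radicals of prime power order would need at least four of them. Zariski's conjecture predicts that none exists. Each application of Theorem \ref{Theorem_Red} lowers the genus by two, so our argument does not exclude towers of arbitrary length in a fixed genus.

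\end{document}
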